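\documentclass[a4paper,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{definition}
\newtheorem{dfn}{Definition}[section]
\newtheorem{rem}[dfn]{Remark}
\theoremstyle{plain}
\newtheorem*{que}{Question}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{thm}[dfn]{Theorem}
\newtheorem{cor}[dfn]{Corollary}
\newtheorem{assmt}[dfn]{Assumption}

\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\NS}{NS}
\DeclareMathOperator{\Spin}{Spin}
\DeclareMathOperator{\CSpin}{CSpin}
\DeclareMathOperator{\SO}{SO}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\C}{\mathbb{C}}
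\newcommand{\D}{\mathbb{D}}
\newcommand{\XX}{\mathbb{X}}
\renewcommand{\O}{\mathcal O}
\renewcommand{\L}{\mathcal L}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Dc}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Av}{\mathcal A}
\newcommand{\step}[1]{\par\medskip\noindent{\bf Step #1:}}

\title{An Algebraic Construction of Kuga-Satake Abelian Varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{K3 surfaces, Kuga-Satake abelian varieties, K3 crystals, formal geometry}
\subjclass[2020]{14J28, 14K10, 14F30, 14B20}

\begin{document}
\begin{abstract}
The Kuga-Satake abelian variety of a K3 surface is defined as a complex torus, and its versions over other fields are derived from the complex one. Rizov asked for a construction within algebraic geometry. In this note we give one, up to isogeny. We build the abelian variety on the supersingular locus out of N\'eron-Severi lattices. Then we deform it by Serre-Tate theory and prove that the resulting formal family is algebraic. The construction also applies to families of varieties with $h^{2,0}=1$ in characteristic $p$ which have enough moduli and a complete supersingular locus of maximal Picard number. No lifting to characteristic zero is needed.
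\end{abstract}
\maketitle

\section*{Introduction}

The Jacobian of a curve was known as a complex torus long before Weil constructed it over an arbitrary field. The Kuga-Satake abelian variety of a K3 surface has so far stayed at the first of these two stages. Our aim is to take it to the second.

We recall what has to be constructed. Kuga and Satake \cite{KS} use the periods of a polarized complex K3 surface to put a complex structure on the even Clifford algebra of its primitive cohomology. The result is an abelian variety $A$ of dimension $2^{19}$, on which an order $\Dc$ in a central simple algebra acts. Deligne \cite{Del} does this in families, after a finite covering of the base. If $V$ is the $\ell$-adic sheaf of primitive cohomology, he obtains an isomorphism of sheaves of algebras
\begin{equation}\label{KSrel}
 C^+(V)\cong \End_{\Dc}(V_\ell A).
\end{equation}
This relation is what the arithmetic applications use. Rizov \cite{Riz} extends $A$ to positive characteristic, and he raises the following problem.
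\begin{que}
Is there a construction of Kuga-Satake abelian varieties which stays within algebraic geometry and does not pass through complex analysis?
\end{que}
Andr\'e \cite{And} gives an algebraic construction of the motive of $A$. As for $A$ itself, the versions in \cite{Riz}, \cite{Mau} and \cite{MP} all begin with the complex period map and extend it to an integral model. So do the versions for other varieties with $h^{2,0}=1$ in \cite{HYZ} and \cite{GY}, where the family therefore has to come from characteristic zero. The recent preprint \cite{OAI} on the algebraicity of the Kuga-Satake correspondence also concerns the analytically defined variety.

Here we start in characteristic $p$, and characteristic zero comes last. Put $k=\bar\F_p$ and $W=W(k)$.
\begin{thmA}
Let $p\geq 5$ be a prime not dividing $d$. Consider the moduli space over $W$ of K3 surfaces with a primitive quasi-polarization of degree $2d$ and a level structure. Let $S$ be a connected component which contains a surface of Picard number $22$. Then the algebraic construction of Section \ref{SecMain} gives a proper, surjective, generically \'etale morphism $S'\to S$ and an abelian scheme $A$ over $S'$, of dimension $2^{19}$, which satisfies \eqref{KSrel}. For every embedding $W\subset\C$, the complex fibers of $A$ are isogenous to the abelian varieties of Kuga and Satake.
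\end{thmA}
Such a component always exists. Transcendental results are needed only afterwards, for two purposes. One is the comparison in the last sentence of the theorem. The other is to know that the moduli stack is connected, so that every K3 surface of degree $2d$ over an algebraically closed field over $W$ occurs in $S$.

Since the complex numbers play no role, the construction applies to families which are given only in characteristic $p$.
\begin{thmB}
Let $p$ be odd, let $S$ be smooth and connected over $k$, and let $\X\to S$ be a smooth projective family with $h^{2,0}=1$ whose cohomology satisfies Assumption \ref{AssCoh}. Let $b\geq4$ be the rank of its primitive second cohomology. Suppose that the Kodaira-Spencer map is injective and that $\dim S>b/2$. Suppose also that the supersingular locus has a complete connected component along which $\rho=b_2$. Then $\X$ has a Kuga-Satake abelian scheme over a finite \'etale covering of $S$, and \eqref{KSrel} holds in $\ell$-adic and in crystalline cohomology. If $b$ is even, a constant summand of rank one is first added to $V$.
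\end{thmB}
Both results are cases of Theorem \ref{Main}, which concerns K3 crystals. The idea is as follows. At a supersingular point the primitive N\'eron-Severi group $N$ is definite and has full rank, and it can take the place of Betti cohomology. We let $C^+(N)$ act on a power of a supersingular elliptic curve. The crystal tells us how to modify this abelian variety by an isogeny and how to deform it. The local pieces glue to a formal abelian scheme along the supersingular locus. That locus is cut out by at most $b/2$ Hasse invariants, which are sections of positive line bundles. If it is complete and $\dim S>b/2$, then there are so few formal functions along it that the formal abelian scheme has to be algebraic.

Several of the ingredients are borrowed. Krishnamoorthy and P\'al \cite{KP} combine Serre-Tate theory with algebraization to extend an abelian scheme from an ample curve, and theirs is the closest earlier work. They take the abelian scheme on the curve as given. Counting formal sections is a classical method; see \cite{Har}, \cite{HM} and \cite{Bos}. The Hasse invariants are those of \cite{vdGK} and \cite{Og2}. The local step is a change of structure group, as in the theory of $G$-displays \cite{Lau}. The gluing is Rapoport-Zink uniformization (\cite{RZ}, \cite{HP}, \cite{Kre}) read backwards: there the abelian scheme is known and the uniformization is deduced.

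The method has clear limits. It says nothing when $\dim S\leq b/2$. Also, we do not exhibit a family which satisfies the hypotheses of Theorem B and is provably out of reach of lifting.

\bigskip\noindent{\bf Notations and conventions}

\medskip\noindent{\bf General.} The prime $p$ is odd, $\ell$ is a prime different from $p$, and $R$ denotes either $k$ or $W$. A \emph{space} is a quasi-separated algebraic space of finite type over $R$. We do not assume it to be separated, because moduli spaces of quasi-polarized K3 surfaces are not. A space over $k$ is \emph{complete} if it is universally closed.

\medskip\noindent{\bf Clifford algebras.} We use the relation $v^2=Q(v)$ and put $(v,w)=vw+wv$. The canonical anti-involution is denoted by $\iota$. If $H$ is non-degenerate of odd rank, then $C^+(H)$ is an Azumaya algebra, and we identify $\det H$ with the odd part of the center of $C(H)$.

\medskip\noindent{\bf $p$-divisible groups.} We write $G^t$ for the dual of $G$ and $\D(G)$ for the Dieudonn\'e crystal of $G^t$. So $\D$ is covariant, and the Hodge filtration is a subbundle $\omega_{G^t}$ with quotient $\Lie G$. We use four standard facts.
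\begin{itemize}
\item On a smooth $k$-scheme, $\D$ is an equivalence between $p$-divisible groups and Dieudonn\'e crystals (Main Theorem 1 in \cite{dJ1}). Lifts of $G$ to a smooth formal $W$-scheme correspond to lifts of the Hodge filtration \cite{Mes}.
\item Over a normal noetherian domain of characteristic $p$, homomorphisms of generic fibers extend (Corollary 1.2 in \cite{dJ2}, applied in codimension one).
\item Serre-Tate: where $p$ is nilpotent, abelian schemes and their homomorphisms have the same infinitesimal deformations as their $p$-divisible groups \cite{Mes}.
\item Rigidity: over a connected $k$-scheme of finite type, a homomorphism of $p$-divisible groups is determined by its fiber at one point.
\end{itemize}

\section{Formal functions along complete subspaces}\label{SecFormal}
This section contains the algebraicity result on which the construction rests. We work in the following situation.
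\begin{assmt}\label{AssFormal}
The space $S$ is smooth and connected of relative dimension $n$ over $R$, and $\lambda$ is a line bundle on $S$.
\begin{itemize}
\item[(i)] There are reduced closed subspaces $S_k=Y_1\supset\dots\supset Y_{r+1}$, with $r<n$, such that $Y_{h+1}$ is the zero locus of a section $a_h$ of a positive power of $\lambda$ on $Y_h$.
\item[(ii)] The space $Z$ is non-empty, connected, complete and \'etale over $Y_{r+1}$.
\item[(iii)] A positive power of $\lambda|_Z$ is the pull-back of $\O(1)$ under a quasi-finite morphism from $Z$ to a projective space.
\end{itemize}
\end{assmt}
Let $T$ be finite over $S$. A \emph{chart} of $T$ is an affine scheme $U$, \'etale over $T$, together with a lift of $U\times_SY_{r+1}\to Y_{r+1}$ to $Z$. Let $\hat\O(U)$ be the completion of $\O(U)$ along $U\times_SY_{r+1}$. These rings define the formal neighborhood $\hat T$ of $Z\times_ST$. For a line bundle $\Nc$ on $S$ we write $H^0(\hat T,\Nc)$ for the module of compatible families of sections over the rings $\hat\O(U)$.

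By excellence, $\O(U)\to\hat\O(U)$ is flat with geometrically regular fibers. So if $T$ is normal, then $\hat\O(U)$ is a product of normal domains. Compatible families of elements of the total fraction rings of the charts of $S$ form a field $K(\hat S)$, because $Z$ is connected. It is a separable extension of the function field $K(S)$.

\begin{lem}\label{Growth}
Let $\Nc$ be a line bundle on $S$. Let $T$ be an integral normal space, finite over $Y_h$, of dimension $\delta\geq r+2-h$. Then there is a constant $c$ such that, for all $i,j\geq0$, the vector space $H^0(\hat T,\Nc^i\otimes\lambda^{-j})$ has dimension at most $c(i+1)^\delta$ and vanishes if $j>ci$.
\end{lem}
\begin{proof}
We use descending induction on $h$.

Let $h=r+1$. Then $\hat T=Z\times_ST$ is a complete normal space of pure dimension $\delta\geq1$. Let $T_1$ be a connected component, and write $\lambda^q=\O(1)$ as in (iii). Let $P$ be the normalization, in the function field of $T_1$, of the image of $T_1$ in projective space. The morphism $T_1\to P$ is quasi-finite and surjective. Hence every prime divisor of $P$ is dominated by a prime divisor of $T_1$.

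Fix a non-zero rational section of $\Nc$ on $T_1$. A product of $q$ sections of $\Nc^i\otimes\lambda^{-j}$ then gives a section of $\O_P(iD)(-j)$, where $D$ is an effective Weil divisor which does not depend on $i$ and $j$. By taking degrees we see that this section vanishes if $j>ci$. If $s_0$ is a non-zero section, then $s\mapsto ss_0^{q-1}$ embeds our vector space in $H^0(P,\O_P(iD)(-j))$. The dimension of the latter is at most $h^0(P,\O_P(iD))\leq c(i+1)^\delta$.

Now let $h\leq r$, and let $a$ be the pull-back of $a_h$ to $T$. It is a section of $\lambda^w$ for some $w>0$. If $a=0$, then $T$ is finite over $Y_{h+1}$ and we are done. Otherwise let $T'$ be the normalization of the reduced zero locus of $a$. The induction hypothesis applies to its components. Let $M$ be a common multiple of the multiplicities in the divisor of $a$.

Let $v$ run through the valuations attached to the height one primes containing $a$ in all the rings $\hat\O(U)$. Each $v(a)$ divides $M$, since the fibers of $\O(U)\to\hat\O(U)$ are reduced. For $t\geq0$ put
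$$
 F^t=\{s\in H^0(\hat T,\Nc^i\otimes\lambda^{-j})\ |\ Mv(s)\geq t\,v(a)\ \text{for all}\ v\}.
$$
This is a decreasing filtration by subspaces. Its intersection is zero, because $a$ lies in the ideal of definition. By normality, a product of $M$ elements of $F^t$ is divisible by $a^t$. So we have a homogeneous polynomial map of degree $M$
$$
 F^t\to H^0(\hat T',\Nc^{Mi}\otimes\lambda^{-Mj-tw}),\qquad s\mapsto (s^M/a^t)|_{\hat T'}.
$$
Suppose that $s$ maps to zero. Then each $Mv(s)-tv(a)$ is positive and divisible by $v(a)$, so $s\in F^{t+1}$. The field $k$ is algebraically closed, so a system of forms with more variables than equations has a non-trivial zero. Hence $\dim F^t/F^{t+1}$ is at most the dimension of the target. By induction, this is at most $c'(Mi+1)^{\delta-1}$, and it is zero if $Mj+tw>c'Mi$. Summing over $t$ gives both assertions.
\end{proof}

\begin{prp}\label{Alg}
Under Assumption \ref{AssFormal}, let $\tilde K$ be the algebraic closure of $K(S)$ in $K(\hat S)$. Then $\tilde K$ is a finite separable extension of $K(S)$. For every line bundle $\Nc$ on $S$, it contains the quotient of any two non-zero elements of $H^0(\hat S,\Nc)$.
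\end{prp}
\begin{proof}
We first note that, for every line bundle $\Nc$,
\begin{equation}\label{rank}
 \operatorname{rank}_R H^0(\hat S,\Nc^i)\leq c_{\Nc}(i+1)^n.
\end{equation}
For $R=k$ this is Lemma \ref{Growth} with $h=1$. For $R=W$ the module is $p$-adically separated and its reduction modulo $p$ embeds in $H^0(\hat S_k,\Nc^i)$, so the same bound holds.

Write a transcendence basis of $K(S)$ over $\Frac R$ as $x_1/x_0,\dots,x_n/x_0$, where the $x_\nu$ are sections of a line bundle $\Nc_0$ on $S$. Let $K_0$ be the field it generates.

Suppose that $u\in K(\hat S)$ is algebraic of degree $e$ over $K_0$. There is a non-zero form $P\in R[x_0,\dots,x_n]$, of some degree $i_0$, such that $Pu$ satisfies a monic equation whose coefficients are forms in the $x_\nu$. By normality $Pu\in H^0(\hat S,\Nc_0^{i_0})$. For $0\leq j<e$, multiply $(Pu)^j$ by the monomials of degree $i-ji_0$. This gives asymptotically $e\,i^n/n!$ independent sections of $\Nc_0^i$. Hence $e\leq n!\,c_{\Nc_0}$. The extension $\tilde K/K(S)$ is separable and its elements have bounded degree, so it is finite.

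Let $s$ and $s'$ be non-zero formal sections of $\Nc$. Suppose that $s/s'$ is transcendental over $K_0$. For $0\leq j\leq i$, multiply $s^j{s'}^{i-j}$ by the monomials of degree $i$. This gives at least $i^{n+1}/n!$ independent sections of $(\Nc\otimes\Nc_0)^i$, which contradicts \eqref{rank}.
\end{proof}

\section{K3 crystals and their $p$-divisible groups}
In this section $S$ is a smooth space over $R$. We show that the supersingular locus of a K3 crystal is cut out as in Assumption \ref{AssFormal}. Then we carry out the Kuga-Satake construction locally, for $p$-divisible groups. We write $\sigma$ for Frobenius and its lifts.

\subsection{The supersingular locus}
\begin{dfn}\label{K3cr}
A \emph{K3 crystal} on $S$ consists of
\begin{itemize}
\item a locally free crystal $H$ on $S_k/W$ of rank $b=2r+1$, with a perfect quadratic form;
\item an isometry $\Phi\colon\sigma^*H[1/p]\to H[1/p]$ of isocrystals;
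\item a line bundle $\lambda$ on $S$, embedded as an isotropic direct summand in the value of $H$ on the $p$-adic completion of $S$.
\end{itemize}
We impose a condition at each closed point $x$ of $S_k$. Let $e,f\in H_x$ be isotropic, with $(e,f)=1$, such that $e$ generates $\lambda_x$ modulo $p$. Let $\mu(t)$ multiply $e$ by $t$ and $f$ by $t^{-1}$, and fix their orthogonal complement. We require that $\Phi(\mu(p)^{-1}H_x)=H_x$.
\end{dfn}
The lattice $\mu(p)^{-1}H_x$ does not depend on $e$ and $f$. The basic example is the primitive cohomology of a family of K3 surfaces, where $\Phi$ is Frobenius divided by $p$ and $\lambda$ is the Hodge bundle. A point is \emph{supersingular} if all slopes of $\Phi$ are zero there.

\begin{lem}\label{Hasse}
There are reduced closed subspaces $S_k=Y_1\supset\dots\supset Y_{r+1}$ such that $Y_{h+1}$ is the zero locus of a section of a positive power of $\lambda$ on $Y_h$, and $Y_{r+1}$ is the supersingular locus.
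\end{lem}
\begin{proof}
For $h\geq1$ let $Y_h$ be the set of closed points $x$ such that $p\Phi^iH_x\subset H_x$ for $1\leq i\leq h$. Then $Y_1=S_k$. Suppose that $Y_h$ is closed, and put $\Psi=p\Phi^h$.

At $x\in Y_h$, the inverse image of $\lambda_x^\perp\subset H_x/pH_x$ is $H'_x=H_x\cap\Phi^{-1}H_x$. It is stable under $\Psi$, which commutes with $\Phi$. Moreover, $x\in Y_{h+1}$ if and only if $\Psi H_x\subset H'_x$.

Evaluate $H$ on the Witt vectors of the perfection of $Y_h$. The map $\Psi$ is integral there, and it preserves $\lambda^\perp$ modulo $p$, since this holds at all closed points. So it induces a $\sigma^h$-linear endomorphism of $(H/pH)/\lambda^\perp=\lambda^{-1}$, that is, a section of $\lambda^{p^h-1}$. Some power of this section is defined on $Y_h$, and its zero locus is $Y_{h+1}$.

If $x\in Y_h\setminus Y_{h+1}$, then $\Psi$ is not nilpotent modulo $p$, so $\Phi$ has the slope $-1/h$. By duality it also has the slope $1/h$. Both multiplicities are at least $h$, so $h\leq r$. Therefore $p\Phi^i$ is integral for all $i$ at the points of $Y_{r+1}$. Their slopes are non-negative, and hence zero.
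\end{proof}

\subsection{Spin $p$-divisible groups}
\begin{dfn}
Let $U$ be \'etale over $S$. A \emph{spin $p$-divisible group} on $U$ is a $p$-divisible group $G$ on the $p$-adic completion of $U$, with an isomorphism of crystals of algebras $C^+(H)\cong\End\D(G)$ which is compatible with Frobenius. We require that the Hodge filtration is $\lambda\cdot H\cdot\D(G)$, and that there is an isomorphism $\psi\colon G\to G^t$ whose adjoint involution is $\iota$.
\end{dfn}

\begin{lem}\label{SpinLem}
\begin{itemize}
\item[(a)] Spin $p$-divisible groups exist \'etale locally, and any two are \'etale locally isomorphic. If $U_k$ is connected, their automorphism group is $\Z_p^\times$.
\item[(b)] Clifford multiplication induces an isomorphism $\lambda\otimes\det H\otimes\Lie G\cong\omega_{G^t}$. A section $v$ of $H$ lies in $\lambda$ if and only if $v\cdot\det H$ annihilates $\omega_{G^t}$.
\item[(c)] At a supersingular closed point $z$, the group $G_z$ is isoclinic of slope $1/2$ and height $2^r$, and $\End^0(G_z)=C^+(H_z[1/p]^{\Phi=1})$.
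\end{itemize}
\end{lem}
\begin{proof}
(a) Let $U$ be affine. Let $\tilde\O$ be the $p$-adic completion of $\O(U)$ if $R=W$, and a smooth $p$-adic lift of $\O(U)$ if $R=k$. Choose a lift $\sigma$ of Frobenius.

Let $\Lambda$ be a split quadratic $\Z_p$-lattice of rank $b$, with a hyperbolic pair $e,f$. Then $C^+(\Lambda)=\End(\Sigma)$ with $\Sigma$ free of rank $2^r$, and $\iota$ is the adjoint involution of a perfect pairing on $\Sigma$. After an \'etale localization we have $H(\tilde\O)=\Lambda\otimes\tilde\O$, in such a way that $e$ generates $\lambda$ on $U$.

Write $\Phi=\gamma\,\mu(p)\,\sigma$. By Definition \ref{K3cr}, the orthogonal matrix $\gamma$ is integral at the Teichm\"uller lift of each closed point. Hence it is integral. After a further \'etale localization, $\gamma$ or $-\gamma$ lifts to $\tilde\gamma\in\Spin(\Lambda)(\tilde\O)$. The element $\tilde\mu=p\,ef+fe$ induces $\mu(p)$ by conjugation, and $\iota(\tilde\mu)\tilde\mu=p$. Put
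$$
 M=\Sigma\otimes\tilde\O,\qquad\varphi=\tilde\gamma\,\tilde\mu\,\sigma .
$$
Since $-1$ acts trivially on $C^+$, the map $\varphi$ induces $C^+(\Phi)$ on $\End M=C^+(H)$. The elements $ef$ and $fe$ are complementary idempotents. So the image of $\varphi$ contains $pM$, and the kernel of $\varphi$ modulo $p$ is $\sigma^*(efM)$. We also have $efM=\lambda\cdot H\cdot M$ on $U$, because $e=efe$.

As $p$ is odd, $\Spin$ and $\SO$ have the same Lie algebra. So the connection of $H$ gives an integrable connection on $M$, whose matrix $\Omega$ has trace zero. Put $u=\tilde\gamma\tilde\mu$. The matrix of forms $du\cdot u^{-1}+\Omega-u\,\sigma^*(\Omega)\,u^{-1}$ is scalar, because $C^+(\Phi)$ is horizontal. Its trace is zero, because $\det u$ is constant. So it vanishes, which means that $\varphi$ is horizontal. Then $M/pM$ is an extension of two subquotients of $\sigma^*(M/pM)$, so the connection is topologically quasi-nilpotent.

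Thus $M$ is a Dieudonn\'e crystal, and $efM$ lifts its Hodge filtration. This gives $G$. The pairing on $M$ is horizontal, it satisfies $\langle\varphi x,\varphi y\rangle=p\,\sigma\langle x,y\rangle$, and $efM$ is Lagrangian. This gives $\psi$.

Let $G'$ be a second spin $p$-divisible group. Then $L=\Hom_{C^+(H)}(\D(G),\D(G'))$ is a crystal of rank one. The two pairings give an isomorphism $L^{\otimes2}\cong\O$ which is compatible with Frobenius. On an \'etale double covering, $L$ has a generator $\theta$ with $\theta^{\otimes2}=1$. It is horizontal, and Frobenius sends it to $\pm\theta$. Multiplying $\theta$ by a suitable unit of $W$ makes the sign positive. Then $\theta$ is an isomorphism of filtered Dieudonn\'e crystals, so $G\cong G'$. The automorphisms are the horizontal units fixed by $\sigma$.

(b) Let $\zeta$ generate $\det H$. The kernel and the image of $e\zeta$ on $M$ are both $efM$. Also, $v\cdot ef=0$ if and only if $v$ is a multiple of $e$.

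(c) All slopes of $\End\D(G_z)$ are zero and $G_z$ is self-dual. The description of $\End^0(G_z)$ follows by taking Frobenius invariants.
\end{proof}

\subsection{Rational structures}
We now formalize the properties of N\'eron-Severi groups that we need. Let $V$ be a lisse $\Q_\ell$-sheaf on $S$ with a quadratic form. Let $Z$ be a connected component of the supersingular locus of $H$.
\begin{dfn}\label{Rat}
A \emph{rational structure} for $(H,V)$ on $Z$ is a locally constant \'etale sheaf $N$ on $Z$ of free $\Z[1/p]$-modules of rank $b$, with a positive definite $\Q$-valued quadratic form, together with
\begin{itemize}
\item an isometry $N\otimes\Q_\ell\cong V|_Z$;
\item for each morphism $T\to Z$, with $T$ smooth over $k$ of dimension at most one, a linear isometric map from $N(T)$ to the horizontal $\Phi$-invariant sections of $H_T[1/p]$, compatible with pull-back.
\end{itemize}
\end{dfn}
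At a closed point $z$ we get $N_z\otimes\Q_p=H_z[1/p]^{\Phi=1}$. So a spin $p$-divisible group satisfies $\End^0(G_z)=C^+(N_z)\otimes\Q_p$.

Fix a stalk $N_0$ of $N$, and put $C_0=C^+(N_0\otimes\Q)$. Let $E$ be a supersingular elliptic curve over $k$, and put $\XX=E[p^\infty]^{2^{r-1}}$. By Lemma \ref{SpinLem}(c) we may fix an isomorphism $C_0\otimes\Q_p\cong\End^0(\XX)$.

\begin{lem}\label{Triv}
Let $T$ be a scheme, \'etale over $Z$, and let $\tau\colon N_0\to N|_T$ be an isometry. Let $G$ be the restriction to $T$ of a spin $p$-divisible group. Then, \'etale locally on $T$, there is a quasi-isogeny $\alpha\colon\XX_T\to G$ such that $\alpha\circ x=\tau(x)\circ\alpha$ at every closed point, for all $x\in C_0$.
\end{lem}
\begin{proof}
Let $z\in T$ be a closed point. Over a reduced strictly henselian local $k$-algebra, an isoclinic $p$-divisible group is isogenous to a constant one (Proposition 3.3 in \cite{OZ}). The kernel of such an isogeny $G\to\XX$ spreads out to a connected \'etale neighborhood of $z$, by which we replace $T$. After shrinking $T$, the quotient $G'$ of $G$ by this kernel has the property that ${\rm Fr}^2/p$ is an isomorphism. Such a group becomes constant on a profinite \'etale covering (Corollary 1.10 in \cite{OZ}).

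So there is a quasi-isogeny $\alpha\colon\XX\to G$ over a connected profinite Galois covering of $T$, and the quasi-endomorphisms of $G$ form a lisse $\Q_p$-sheaf $\mathcal E$ on $T$.

Let $x\in C_0$. Then $\tau(x)$ gives an element in the stalk of $\mathcal E$ at each closed point. By Definition \ref{Rat} and the full faithfulness of $\D$, these elements form a section over every smooth curve mapping to $T$. Hence they form a section over $T$. Indeed, this can be checked modulo powers of $p$ on connected finite \'etale coverings, and there any two closed points are joined by a chain of curves.

By the Skolem-Noether theorem we can change $\alpha$ so that the required relation holds at one point. It then holds everywhere. The Galois group of the covering multiplies $\alpha$ by elements which commute with $C_0$, that is, by scalars. These scalars preserve the pull-back of $\psi$, which is constant by rigidity. So they are $\pm1$, and $\alpha$ is defined on a covering of degree at most two.
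\end{proof}

\section{Construction of Kuga-Satake abelian schemes}\label{SecMain}
We can now state the main result. We prove it in the next two subsections.
\begin{thm}\label{Main}
Let $S$ be a smooth connected space of relative dimension $n$ over $R$. Let $H$ be a K3 crystal on $S$ of rank $b=2r+1\geq5$, and let $V$ be a lisse $\Q_\ell$-sheaf on $S$ with a quadratic form. Let $Z$ be a connected component of the supersingular locus. Assume that
\begin{itemize}
\item[(1)] $n>r$;
\item[(2)] $Z$ is complete, and $\lambda$ is not horizontal along any curve in $Z$;
\item[(3)] $(H,V)$ has a rational structure on $Z$.
\end{itemize}
Then there are a normal integral space $S'$, a proper, surjective, generically \'etale morphism $S'\to S$, and an abelian scheme $A$ over $S'$ of dimension $g=2^{b-2}$ with the following property. An order $\Dc$ in a central simple $\Q$-algebra of dimension $2^{b-1}$ acts on $A$, and there is an isomorphism of lisse sheaves of algebras
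$$
 \theta\colon C^+(V)|_{S'}\cong\End_{\Dc}(V_\ell A).
$$
If $R=k$, then $S'\to S$ can be taken finite \'etale, and there is also an isomorphism of crystals of algebras $C^+(H)|_{S'}\cong\End_{\Dc}\D(A[p^\infty])$ which is compatible with Frobenius.
\end{thm}

\subsection{The formal abelian scheme}\label{SecGlue}
We first construct one abelian variety over $k$. The algebra $C_0$ is a matrix algebra of size $2^{r-1}$ over a quaternion algebra, which may be split. Since $r\geq2$, it has a left ideal $P$ of dimension $2^{2r-1}=g$. The form ${\rm tr}(\iota(x)y)$ on $P$ is positive definite. Choose a lattice $P_\Z\subset P$ on which it is integral, and put
$$
 B=P_\Z\otimes_\Z E.
$$
Then $C_0\subset\End^0(B)$, and the form gives a polarization $\mu_B$ whose Rosati involution induces $\iota$ on $C_0$. Let $D$ be the centralizer of $C_0$ in $\End^0(B)$. It is central simple of dimension $2^{2r}$. Fix a basis of $B[4]$.

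Put $m=2^r$. By the Skolem-Noether theorem there is a $C_0$-linear quasi-isogeny $B[p^\infty]\to\XX^m$, and we fix one. It identifies $D\otimes\Q_p$ with $M_m(\Q_p)$. Put
$$
 \Dc=D\cap\End(B)[1/p]\cap M_m(\Z_p).
$$
The quasi-isogenies $\psi_0\colon\XX\to\XX^t$ which induce $\iota$ are unique up to a scalar. Hence $\mu_B$ acts on $\XX^m$ as a scalar multiple of $\psi_0\otimes\Xi$, where $\Xi\in M_m(\Z_p)$ is a matrix which is not divisible by $p$.

Next we define the group by which we glue. Let $\mathbb K$ be the compact open subgroup of $\CSpin(N_0)(\A_f^p)$ which preserves the prime-to-$p$ Tate module of $B$ and acts trivially on $B[4]$. Its image in $\SO(N_0)(\A_f^p)$ is open. So the isometries of $N_0$ which lie in this image form a subgroup $\Gamma$ of finite index in ${\rm O}(N_0)$. Let $\Delta$ be the inverse image of $\Gamma$ in $\CSpin(N_0)(\Q)\cap\mathbb K$, and let $p^*=\pm p$ be congruent to $1$ modulo $4$. We have an exact sequence
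\begin{equation}\label{Delta}
 1\to(p^*)^\Z\to\Delta\to\Gamma\to1.
\end{equation}
Indeed, every element of $\Gamma$ lifts to $\CSpin(N_0)(\Q)$ by Hilbert's Theorem 90. The lift can be rescaled to lie in $\mathbb K$, since every element of $(\A_f^p)^\times$ is the product of a rational number and a unit congruent to $1$ modulo $4$. For $c\in\Delta$ the rational number $\iota(c)c$ is positive and is a unit away from $p$. So $c$ multiplies $\mu_B$ by a power of $p$.

Let $Z'$ be a connected component of the finite \'etale covering $\Isom(N_0,N)/\Gamma$ of $Z$. From now on, charts and the formal neighborhood $\hat S$ are taken with respect to $Z'$.

\begin{prp}\label{FormalKS}
There is a polarized formal abelian scheme $A$ of dimension $g$ on $\hat S$, with a level $4$-structure and an action of $\Dc$, which has the following properties.
\begin{itemize}
\item[(a)] On small charts $A[p^\infty]=G^m$, where $G$ is a spin $p$-divisible group. The order $\Dc$ acts through $M_m(\Z_p)$, and the polarization is a unit multiple of $\psi\otimes\Xi$. On overlaps these identifications differ by isomorphisms of spin $p$-divisible groups.
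\item[(b)] The fibers of $A$ over $Z'$ are supersingular, and on $Z'$ there is an isomorphism of algebras $\theta\colon C^+(V)\cong\End_{\Dc}(V_\ell A)$.
\item[(c)] On $\hat S$ one has $\lambda^g\cong\det\omega_A\otimes\det\omega_{A^t}$.
\end{itemize}
\end{prp}
\begin{proof}
Cover $Z'$ by charts $U_i$, and let $Z_i\subset U_i$ be the supersingular locus. We may assume that $N$ has trivializations $\tau_i$ on $Z_i$ which lie in the tautological $\Gamma$-orbit. By Lemmas \ref{SpinLem} and \ref{Triv}, we may also assume that there are spin $p$-divisible groups $G_i$ on $U_i$ and quasi-isogenies $\alpha_i\colon\XX\to G_i$ on $Z_i$ which are compatible with $\tau_i$.

There is a unique abelian scheme $A_i$ over $Z_i$ with $A_i[p^\infty]=G_i^m$ and with a $p$-power quasi-isogeny $\rho_i\colon B\times Z_i\to A_i$ which induces $\alpha_i^m$. It inherits from $B$ the level structure and the action of $\Dc$. We polarize it by the unique multiple $p^j\mu_B$ which is an isogeny not divisible by $p$. By rigidity, this polarization acts on $G_i^m$ as a unit multiple of $\psi\otimes\Xi$. The group $G_i^m$, its $\Dc$-action and its polarization are defined on the $p$-adic completion of $U_i$. So by the Serre-Tate theorem, $A_i$ extends with all its structure to the formal spectrum of $\hat\O(U_i)$.

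On a connected chart over $U_i$ and $U_j$ we have $\tau_i=\tau_j\circ\gamma$ with $\gamma\in\Gamma$. Lift $\gamma$ to $c\in\Delta$, and put $\beta=\alpha_j\circ c\circ\alpha_i^{-1}$. At each closed point $z$ the quasi-isogeny $\beta$ is $C^+(N_z)$-linear. After an \'etale localization there is an isomorphism $\epsilon\colon G_i\to G_j$ of spin $p$-divisible groups. Then $\epsilon^{-1}\beta$ is central in $\End^0(G_{i,z})$. By rigidity, $\beta=u\epsilon$ with $u\in\Q_p^\times$.

By \eqref{Delta}, exactly one lift $c$ of $\gamma$ makes $u$ a unit. For this lift, $\rho_j\circ c\circ\rho_i^{-1}$ is an isomorphism $A_i\to A_j$ over the supersingular locus. It is $\Dc$-linear and respects the level structures. It respects the polarizations up to a power of $p$, and hence exactly. By the Serre-Tate theorem it extends to the formal neighborhood, because $u\epsilon$ does. The uniqueness of $c$ gives the cocycle condition. So the $A_i$ glue, and (a) holds.

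On $Z_i$, the quasi-isogeny $\rho_i$ identifies $\End_{\Dc}(V_\ell A)$ with $\End_D(V_\ell B)=C_0\otimes\Q_\ell$, and $\tau_i$ identifies the latter with $C^+(V)$. These identifications glue, because conjugation by $c$ is $\gamma$. This proves (b).

By (a) and Lemma \ref{SpinLem}(b) we have $\lambda\otimes\det H\otimes\Lie A\cong\omega_{A^t}$. Now take determinants, and use that $g$ is even and that $(\det H)^2$ is trivial. This proves (c).
\end{proof}

Let $d'^2$ be the degree of the polarization. Then $A$ defines a morphism $\hat S\to\Av$, where $\Av$ is a connected component of the moduli scheme over $R$ of polarized abelian schemes of this degree, with a level $4$-structure and an action of $\Dc$. The scheme $\Av$ is finite over $\Av_{g,d',4}$. The line bundle $\det\omega_A\otimes\det\omega_{A^t}$ is ample on $\Av$. Indeed, $A\mapsto(A\times A^t)^4$ is a quasi-finite morphism to $\Av_{8g,1,4}$, and there the Hodge bundle is ample (Ch.~V, \S2 in \cite{FC}).

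\begin{lem}\label{QF}
The morphism $Z'\to\Av$ is quasi-finite. Hence $S$, $\lambda$ and $Z'$ satisfy Assumption \ref{AssFormal}.
\end{lem}
\begin{proof}
If $A$ is constant along a curve, then $\omega_{A^t}$ is horizontal along it. By Lemma \ref{SpinLem}(b), so is $\lambda$, and this is excluded by hypothesis (2). Together with Proposition \ref{FormalKS}(c), this gives part (iii) of the assumption. Part (i) follows from Lemma \ref{Hasse} and hypothesis (1). Part (ii) holds because $Z'$ is finite \'etale over $Z$.
\end{proof}

\subsection{Algebraization}
\begin{proof}[Proof of Theorem \ref{Main}]
Let $\tilde K$ be the field of Proposition \ref{Alg}. There are four steps.

\step{1} We algebraize $A$. Embed $\Av$ in a projective space by a power of $\det\omega_A\otimes\det\omega_{A^t}$. The affine coordinates of $\hat S\to\Av$ are quotients of formal sections of a power of $\lambda$. By Proposition \ref{Alg} they lie in $\tilde K$. So we get a $\tilde K$-point of $S\times_R\Av$.

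Let $S_1$ be the normalization in $\tilde K$ of the closure of this point. It is separated, of finite type and generically \'etale over $S$. We write $A$ also for the universal abelian scheme on it. The rings $\hat\O(U)$ are normal, so $\hat S\to S\times_R\Av$ factors through $S_1$.

At a closed point of $Z'$ we get maps of complete local rings $\hat\O_S\to\hat\O_{S_1}\to\hat\O_S$ whose composite is the identity. The ring in the middle is a domain, and its dimension is at most that of $\hat\O_S$. So both maps are isomorphisms. Hence $Z'$ maps to the open subspace $S_2\subset S_1$ on which $S_1\to S$ is \'etale. Assumption \ref{AssFormal} holds for $S_2$ and $Z'$, with the same formal neighborhood $\hat S$.

\step{2} We algebraize $\theta$. We use the following remark: \emph{if $I\to S_2$ is affine and of finite type, then a section of $I$ over $\hat S$ comes from a $\tilde K$-point of $I$.} Indeed, let $u$ be a function on the generic fiber of $I$. It extends to a section on $I$ of the pull-back of $\O(F)$, for some effective divisor $F$ on $S_2$. So its value on the given section lies in $H^0(\hat S,\O(F))$. By Proposition \ref{Alg} for $S_2$, this value is algebraic over $\tilde K$, and so it lies in $\tilde K$.

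Choose a lisse lattice $L\subset C^+(V)$ on $S$ such that $\theta(L)\subset\End(T_\ell A)$ on $Z'$. Let $J_\nu$ be the finite \'etale space $\Hom(L/\ell^\nu L,\End A[\ell^\nu])$ over $S\times_R\Av$. The section $\theta$ of $J_\nu$ over $Z'$ extends uniquely to $\hat S$. By the remark it comes from a $\tilde K$-point, and this point extends over the normal space $S_1$. Letting $\nu$ vary, we extend $\theta$ to $S_1$. It is an isomorphism of algebras onto $\End_{\Dc}(V_\ell A)$, since this is so at one point.

\step{3} We show that $S_1\to S$ is proper. Let $O$ be a discrete valuation ring with a morphism to $S$, whose generic point lifts to the generic point of $S_1$. We have to extend $A$ over $O$.

The inertia group acts trivially on $V$. So its action on $V_\ell A$ commutes with $\Dc$ and with $\End_{\Dc}(V_\ell A)$, and hence it is scalar. The Weil pairing shows that the scalars are $\pm1$. The action is also unipotent, because the $4$-torsion is rational (Raynaud's criterion). Hence it is trivial, and $A$ has good reduction. The endomorphisms and the level structure extend, and so does the polarization (see \S1 in \cite{Riz}). By the valuative criterion $S_1\to S$ is proper, and therefore it is surjective. This proves the first part of the theorem, with $S'=S_1$.

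\step{4} Let $R=k$. Locally on $S\times\Av$, consider the $\Dc$-linear isomorphisms $G^m[p^\nu]\to A[p^\nu]$ under which the polarization becomes a unit multiple of $\psi\otimes\Xi$. Take the quotient by the free action of $(\Z/p^\nu)^\times$. By Lemma \ref{SpinLem}(a), these quotients glue to a space $I_\nu$ which is affine and of finite type over $S\times\Av$. By Proposition \ref{FormalKS}(a) and Step 2 we have compatible $\tilde K$-points of the fiber products $I_\nu\times J_\nu$ over $S\times\Av$. The residue fields of their images stabilize at a subfield $K'\subset\tilde K$.

Define $S'$ like $S_1$, with $K'$ in place of $\tilde K$. Then $\theta$ is defined on $S'$, and $S'\to S$ is proper by Step 3. We claim that it is \'etale. To check this we may replace $S$ by an affine scheme which is \'etale over it and on which $G$ exists.

Let $O'$ be the complete local ring of $S'$ at a closed point, and let $O$ be that of $S$ at its image. Over a separable closure of $\Frac O'$, our points of the $I_\nu$ come from an isomorphism $\beta\colon G^m\to A[p^\infty]$. The Galois group multiplies $\beta$ by scalars, and the polarization shows that these are $\pm1$. So $\beta$ is defined over an extension of degree at most two. By \cite{dJ2} it extends over the normalization $O''$ of $O'$ in that extension.

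Apply the Serre-Tate theorem to the closed fiber of $(A,\beta)$ and to the group $G^m$ over $O$. We obtain a polarized abelian scheme over $O$, with a level structure and an action of $\Dc$, whose pull-back to $O''$ is $A$, compatibly with $\beta$. Since $J_\nu$ is \'etale, it follows that $\Spec O''\to I_\nu\times J_\nu$ factors through $\Spec O$.

The ring $O''$ is finite over the complete local ring of $S\times\Av$, and hence over $O$. These two domains have the same dimension, so $O\subset O''$. The factorization also shows that $K'\subset\Frac O$. Thus the local ring of $S'$ is contained in $O''\cap\Frac O=O$. It is dense in the finite $O$-module $O'$, so $O'=O$. This proves the claim, and so $S'\to S$ is finite \'etale.

The same argument shows that the $K'$-points of the $I_\nu$ extend over every complete local ring of $S'$, and hence over $S'$. So \'etale locally we have isomorphisms $A[p^\infty]\cong G^m$ which are well defined up to $\Z_p^\times$. They give the crystalline isomorphism.
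\end{proof}

\begin{rem}
Hypothesis (1) is used only through Section \ref{SecFormal}. If $n\leq r$, then $Z$ may be a point, and a formal function along a point need not be algebraic. Hypothesis (3) is what makes the gluing possible. Without it, the gluing data would lie in a $p$-adic group, and this group does not act on $B$.
\end{rem}

\section{Applications}
In Section \ref{SecFam} we verify the hypotheses of Theorem \ref{Main} for families of varieties and prove Theorem B. In Sections \ref{SecK3} and \ref{SecComp} we treat K3 surfaces and prove Theorem A.

\subsection{Families with $h^{2,0}=1$}\label{SecFam}
Let $S$ be smooth and connected over $R$. Let $\pi\colon\X\to S$ be smooth and proper, with geometrically connected fibers of dimension $e\geq2$. Let $\L$ be a line bundle on $\X$. We suppose that $\L$ is relatively ample, or that $e=2$ and $\L^2>0$.
\begin{assmt}\label{AssCoh}
The sheaves $R^j\pi_*\Omega^i_{\X/S}$ are locally free, the Hodge spectral sequence of $\pi$ degenerates, and $h^{2,0}=h^{0,2}=1$. The fibers over closed points of $S_k$ have torsion-free crystalline cohomology. The degree $\L^e$ is prime to $p$, and the form $x\cdot y\cdot\L^{e-2}$ on $H^2_{\rm dR}$ is perfect.
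\end{assmt}
Let $H$ and $V$ be the primitive parts of the second crystalline and $\ell$-adic cohomology, twisted by $(1)$. Give them the form $Q(x)=-x^2\cdot\L^{e-2}$, and put $\lambda=\pi_*\Omega^2_{\X/S}$. If the rank is even, add a constant summand with the form $x^2$.

By Mazur's theorem (Theorem 8.26 in \cite{BO}), the Hodge numbers are the elementary divisors of Frobenius, and Frobenius determines the Hodge filtration modulo $p$. This gives the condition of Definition \ref{K3cr}, so $H$ is a K3 crystal. By the Kodaira-Spencer map we mean the map $T_S\to\Hom(\lambda,\lambda^\perp/\lambda)$ induced by the connection. We call it injective if it is injective at every point.

\begin{lem}\label{NSLem}
Let $Z$ be a connected component of the supersingular locus. If all geometric fibers over $Z$ have $\rho=b_2$, then $(H,V)$ has a rational structure on $Z$.
\end{lem}
\begin{proof}
We may ignore the constant summand. For a geometric point $z$ of $Z$, let $N_z\subset V_z$ be the primitive part of the image of $\NS(\X_z)[1/p]$. It is positive definite by the Hodge index theorem. For each prime $\ell'\neq p$ we have $\NS(\X_z)\otimes\Z_{\ell'}=H^2(\X_z,\Z_{\ell'}(1))$. So the specialization maps between the $N_z$ are bijective. To see that the $N_z$ form a locally constant sheaf, it is therefore enough to show that $V|_Z$ is constant on an \'etale neighborhood of each closed point $z$.

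The N\'eron-Severi groups of the generic fibers are defined over finite extensions. So $V$ becomes constant on a finite surjective covering $Z_1\to Z$ with $Z_1$ normal. Pass to an \'etale neighborhood of $z$ over which each component of $Z_1$ has exactly one point above $z$, and each irreducible component of $Z_1\times_ZZ_1$ has a point above $z$. An element of $V_z$ extends to a section over $Z_1$. The two pull-backs of this section to $Z_1\times_ZZ_1$ agree, so it descends.

Finally, let $T\to Z$ be a smooth connected curve and let $\xi\in N(T)$. A multiple of $\xi$ is the class of a line bundle on the generic fiber, and this bundle extends to $\X_T$. Its crystalline Chern class gives the required horizontal section.
\end{proof}

\begin{proof}[Proof of Theorem B]
Here $r$ is the integral part of $b/2$, so hypothesis (1) of Theorem \ref{Main} holds. Hypothesis (2) follows from completeness and the injectivity of the Kodaira-Spencer map. Hypothesis (3) is Lemma \ref{NSLem}.
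\end{proof}

\begin{cor}
Let $\X\to S$ be as in Theorem B. Then Frobenius acts semisimply on the second $\ell$-adic cohomology of any model of a closed fiber over a finite field.
\end{cor}
\begin{proof}
The assertion is insensitive to finite extensions. So we may choose a finite field over which $\X$, $S'$, $A$ and its endomorphisms are defined. At a point of $S'$ in the image of $Z'$, a power of Frobenius acts trivially on $V$ and on $\End(V_\ell A)$. This power fixes $\theta$, because $\theta$ is determined by one stalk. So at every closed point, $V\otimes\det V\subset C^+(V)$ embeds equivariantly in $\End(V_\ell A)$. Frobenius is semisimple on $V_\ell A$.
\end{proof}

\subsection{K3 surfaces}\label{SecK3}
Let $p\geq5$ be prime to $d$. The stack of K3 surfaces with a primitive quasi-polarization of degree $2d$ is smooth over $W$ of relative dimension $19$. A level structure gives a finite \'etale covering which is an algebraic space; see \S2 in \cite{Mau}. The universal family satisfies Assumption \ref{AssCoh} with $b=21$, and its Kodaira-Spencer map is an isomorphism.

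The Kummer surface of $E\times E$ has Picard number $22$ and an elliptic fibration with a section. So it has a primitive class of square $2d$, and reflections make this class nef, up to sign. Thus there is a component $S$ as in Theorem A. Let $Z$ be the connected component of its supersingular locus through a point of Picard number $22$.

\begin{lem}
All geometric fibers over $Z$ have Picard number $22$, and $Z$ is complete.
\end{lem}
\begin{proof}
The Picard number is constant in a connected family of K3 surfaces of infinite height (\S1 in \cite{Art}). This gives the first assertion.

For the second, let $(X,\L)$ be a point of $Z$ over $k'((t))$, where $k'$ is algebraically closed. For $p\geq5$, a K3 surface of geometric Picard number $22$ over $k'((t))$ has potentially good reduction (\cite{RS}; see also \cite{BL}). So we may assume that $X$ has a smooth model. Let $\L_0$ be the specialization of $\L$.

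If $\L_0$ is not nef, then it is negative on a $(-2)$-curve. This curve does not lift, since $\L$ is nef. The elementary transformation in the curve gives another smooth model and replaces $\L_0$ by its reflection (\S2 in \cite{Og1}; see also \S4 in \cite{Mau}). This lowers the degree of $\L_0$ with respect to a fixed ample class. So after finitely many steps $\L_0$ is nef. It is primitive, because the cokernel of specialization has no torsion prime to $p$, and $p\nmid2d$. The level structure extends as well. This verifies the valuative criterion.
\end{proof}

Since $19>10$, Lemma \ref{NSLem} and Theorem \ref{Main} with $R=W$ give the space $S'$ and the abelian scheme $A$ of Theorem A. This completes the construction.

\subsection{Comparison with the transcendental construction}\label{SecComp}
Only now do we use Hodge theory. Fix an embedding $W\subset\C$.
\begin{prp}
The fiber of $A$ at a complex point of $S'$ is isogenous to the classical Kuga-Satake abelian variety of the corresponding K3 surface.
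\end{prp}
\begin{proof}
Let $T$ be a smooth connected variety which is dominant and generically finite over a component of $S'_\C$. We choose it so that the classical abelian scheme $A^{\rm cl}$ exists on $T$, with its order $\Dc^{\rm cl}$ and the relation \eqref{KSrel}. Isogenies specialize, so it is enough to find an isogeny $A\to A^{\rm cl}$ over some such $T$. We may assume that the monodromy of $V$ is Zariski dense in $\SO(V)$ (\S6 in \cite{Del}).

At a base point, $V_\ell A$ and $V_\ell A^{\rm cl}$ are both free of rank one over $C^+(V)$. On each of them a loop acts by a unit of $C^+(V)$, and conjugation by this unit is the monodromy of $C^+(V)$. So the two representations differ by a character. Both are symplectic, so the character has finite order. After enlarging $T$ they are isomorphic, and over $\bar\Q_\ell$ they are multiples of the irreducible spin representation.

Now consider
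$$
 M=\Hom_{\pi_1(T)}\bigl(H_1(A,\Q),H_1(A^{\rm cl},\Q)\bigr).
$$
It contains an isomorphism, since $M\otimes\Q_\ell$ does. Also, $M\otimes\C$ is a simple module over $\Dc^{\rm cl}\otimes\Dc^{\rm op}\otimes\C$. By the theorem of the fixed part, $M$ is a Hodge structure of weight zero. Its Hodge components are submodules. So there is only one component, and it has type $(0,0)$. Hence every element of $M$ comes from $\Hom(A,A^{\rm cl})\otimes\Q$.
\end{proof}
This proves the last sentence of Theorem A. By specialization, the fibers of $A$ in characteristic $p$ are isogenous to the abelian varieties of \cite{Riz}, at the primes where those are defined.

\end{document}
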